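\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\tf}{\tilde f}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\pitchfork}
\newcommand{\Homeo}{\operatorname{Homeo}}

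\begin{document}
\sloppy

\title{Bounded geodesic tracking for all orbits\\ of higher genus surface homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a homeomorphism isotopic to the identity of a closed orientable surface of genus at least two, whose contractible fixed points lie in a disc. We prove two structure theorems. They concern every orbit, whatever its speed, and their errors are uniformly bounded.\\
-- There is a canonical finite family of chaotic subsurfaces and minimal geodesic laminations such that every orbit segment is homotopic to a concatenation of boundedly many geodesic segments, each staying close to one member of the family.\\
-- If $f$ has zero entropy, there is no chaotic subsurface and the orbits themselves follow the leaves. In particular, every lifted half-orbit is bounded or goes to infinity along a leaf. This extends the Weil--Anosov theory from flows to homeomorphisms.
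\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The lifted orbits of a circle homeomorphism stay at bounded distance from those of a translation. For flows on closed hyperbolic surfaces, the role of translations is played by geodesics. By the work of Weil, Anosov and Aranson--Grines--Zhuzhoma (see \cite{NZ}), if a flow has finitely many rest points, then each lifted half-orbit is bounded or stays at bounded distance from a geodesic ray. The underlying reason is that flow lines do not cross. The trajectories of a homeomorphism do cross, and this can create horseshoes. We show in this paper that, outside the subsurfaces filled by such horseshoes, a homeomorphism turns around the surface in the same way as a flow.

\subsection*{Homotopical rotation sets}

Let $S=\Hy/\Gamma$ be a closed orientable surface of genus $g\ge2$, and let $f\in\Homeo_0(S)$ be a homeomorphism isotopic to the identity. Its lift $\tf$ commuting with $\Gamma$ extends by the identity to $\partial\Hy$. We call \emph{direction} of $f$ any oriented geodesic $(\alpha,\beta)$ of $\Hy$ such that
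\[x_k\longrightarrow\alpha\qquad\text{and}\qquad \tf^{n_k}(x_k)\longrightarrow\beta\]
for some $x_k\in\Hy$ and $n_k\ge0$. The directions form a compact subset $\D(f)$ of $T^1S$, invariant under the geodesic flow. The homotopical rotation set $\rho(f)$ of Guih\'eneuf and Militon \cite{GM} records those directions that are travelled at positive speed, together with their speeds. Here is what is known about them.
\begin{itemize}
\item \emph{Closed geodesics.} Two closed geodesics of $\rho(f)$ that cross, or one that crosses itself, force positive entropy and infinitely many periodic orbits \cite[Theorems E and F]{GM}. That paper asks what happens for non closed geodesics, starting with recurrent ones.
\item \emph{Typical orbits.} Garc\'ia-Sassi, Guih\'eneuf and Lessa \cite{GGL} proved that almost every orbit, for an ergodic measure of positive speed, follows a geodesic up to a sublinear error. These geodesics fall into finitely many classes, each of which is chaotic or a minimal lamination. The chaotic classes are studied further in \cite{Gui}.
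\item \emph{Bounded deviations.} Guih\'eneuf and Tal \cite{GT1,GT2} bounded the number of times an orbit crosses the boundary of the subsurface of such a class. Liu and Tal \cite{LT} bounded the non-wandering orbits of $\tf$ when the fixed point set is inessential and all periodic orbits are contractible.
\end{itemize}
These results leave out the parts of the surface where no measure has positive speed, although orbits can be unbounded there. Nor do they make an arbitrary orbit follow a geodesic. In an unpublished manuscript, Handel \cite{Han} put forward the idea that in zero entropy \emph{all} orbits should track a geodesic lamination. The authors of \cite{GGL}, through whom we know this manuscript, report that no accepted proof is available. Classifying the homeomorphisms with inessential fixed point set and no rotational horseshoe is also proposed in \cite{GT1}. On the sphere, the structure of zero entropy maps is described in \cite{FH,LCT2}.

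\subsection*{Review of the results}

A fixed point of $f$ is \emph{contractible} if its lifts are fixed by $\tf$. Throughout the paper we assume:
\begin{equation}\tag{I}\label{I}
\text{the contractible fixed points of $f$ are contained in an open disc of $S$.}
\end{equation}
This holds for instance if there are finitely many of them. The hypothesis cannot be dropped (Section~\ref{SecEx}).

If $\tf^q(z)=Tz$ with $q\ge1$ and $T\in\Gamma\setminus\{1\}$, we call the axis of $T$ a \emph{periodic axis}, and its projection a \emph{periodic geodesic}. Consider the equivalence relation on periodic geodesics generated by crossing. Each class that is not reduced to one simple closed geodesic fills a subsurface with geodesic boundary, which we call a \emph{chaotic piece}. The chaotic pieces have disjoint interiors, so there are at most $2g-2$ of them. We define $\Lambda(f)\subset S$ as the union of the projections of those minimal subsets of $\D(f)$ that are not contained in a chaotic piece.

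\begin{thm}\label{ThA}
Let $f\in\Homeo_0(S)$ satisfy \eqref{I}. Then $\Lambda(f)$ is a finite disjoint union of minimal geodesic laminations, and it misses the interiors of the chaotic pieces. Moreover, there exist $N$ and $C$ such that, for all $x\in\Hy$ and $n\in\Z$, the geodesic segment $[x,\tf^n(x)]$ can be cut into at most $N$ segments, each of which
\begin{itemize}[nosep]
\item has length at most $C$, or
\item lies within distance $C$ of a lift of a chaotic piece, or
\item lies within distance $C$ of a lift of a leaf of $\Lambda(f)$.
\end{itemize}
\end{thm}

If $\rho(f)$ is trivial, there is no chaotic piece. So the theorem says that sublinear diffusion, if it occurs, takes place along a lamination. In zero entropy we control the orbits themselves, and not only their homotopy classes.

\begin{thm}\label{ThB}
Let $f\in\Homeo_0(S)$ satisfy \eqref{I} and have zero topological entropy. Then $f$ has no chaotic piece, and there exist $N$ and $C$ with the following property. For every $x\in\Hy$, the set $\Z$ is a union of at most $N$ intervals $J$ such that either $\{\tf^n(x)\mid n\in J\}$ has diameter at most $C$, or
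\[d\big(\tf^n(x),w(s_n)\big)\le C\qquad\text{for all }n\in J,\]
for some lift $w:\R\to\Hy$ of a leaf of $\Lambda(f)$ and some monotone sequence $(s_n)_{n\in J}$.

In particular, every half-orbit of $\tf$ is either bounded, or converges to a point of $\partial\Hy$ while staying at bounded distance from a lifted leaf of $\Lambda(f)$.
\end{thm}

This proves, on the closed surface and with bounded error, a tracking statement of the kind proposed by Handel. Theorem~\ref{ThA} also has the following consequences.

\begin{coro}\label{CorC}
Let $f\in\Homeo_0(S)$ satisfy \eqref{I}.
\begin{enumerate}[nosep]
\item Each end of each direction of $f$ is asymptotic to a lift of a chaotic piece or of a leaf of $\Lambda(f)$.
\item If two recurrent directions cross in $S$, or if one crosses itself, then they lie in a chaotic piece and $f$ has positive entropy.
\item Let $\gamma$ be a closed geodesic. The number of lifts of $\gamma$ separating $x$ from $\tf^n(x)$ is bounded independently of $x$ and $n$ if and only if $\gamma$ crosses no periodic geodesic and no leaf of $\Lambda(f)$.
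\end{enumerate}
\end{coro}

The proofs use the forcing theory of Le Calvez and Tal \cite{LCT1,LCT2}, and no invariant measure. As \cite{GM} shows, the main difficulty is that trajectories may cross geometrically without intersecting transversally in the space of leaves. In Section~\ref{SecTame} we perturb the transverse foliation so that its leaves are uniformly bounded, except for ends that spiral towards finitely many closed leaves. In Section~\ref{SecSimple} we prove a coarse Poincar\'e--Bendixson theorem for paths without transverse self-intersection. In Section~\ref{SecCreat} we create periodic orbits from repeated crossings. These tools give the central estimate in Section~\ref{SecBound}, from which the theorems follow in Sections~\ref{SecA} and~\ref{SecB}.

\subsection*{Some open questions}

\begin{enumerate}[label=\arabic*)]
\item Does Theorem~\ref{ThB} hold if one only assumes that no iterate of $f$ has a rotational horseshoe?
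\item When \eqref{I} fails, do similar results hold in each component of the complement of the fixed point set, for its own hyperbolic metric?
\item Is every recurrent direction in the interior of a chaotic piece a limit of periodic axes?
\end{enumerate}

\section{Preliminaries}\label{SecPrel}

We fix $f$ satisfying \eqref{I}. The word ``bounded'' refers to bounds that do not depend on the orbit or path under consideration. Paths are compact, and $\eta[s,t]$ denotes a restriction of $\eta$.

\subsection{Hyperbolic geometry}

Two geodesics \emph{cross} if they meet transversally. A \emph{minimal set} is a minimal set $M$ of the geodesic flow of $S$; its \emph{leaves} are the lifts to $\Hy$ of its orbits. The lifts of a family of closed geodesics are called its \emph{lines}. A path \emph{$C$-follows} a segment $[p,q]$ if it lies in the $C$-neighbourhood of $[p,q]$, starts within $C$ of $p$ and ends within $C$ of $q$. Using the orthogonal projection, one sees that successive subsegments are then followed by successive subpaths.

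We freely use the thinness of triangles and the following classical facts (see \cite{CB} for laminations).
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} Given $r$, two distinct lines of a finite family of closed geodesics stay $r$-close only over a bounded length. The same holds for a lift of a closed geodesic $c$ and a leaf of a minimal set whose projection is not $c$.
\item\label{G2} Let $U_n\in\Gamma$ and $o\in\Hy$. If $U_no$ and $U_n^{-1}o$ tend to distinct points of $\partial\Hy$, then the axis of $U_n$ tends to the geodesic joining these points.
\item\label{G3} Let $E$ be a non closed minimal lamination, or a family of closed geodesics connected by crossings and not reduced to a simple one. Then $E$ fills a subsurface $\Sigma(E)$ with geodesic boundary, whose lifts are closed convex sets. A segment joining two boundary lines of a lift crosses a lift of $E$. A recurrent geodesic meeting the interior of $\Sigma(E)$ crosses $E$, unless $E$ is a lamination containing it. A family of closed geodesics has a finite subfamily filling the same subsurface.
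\end{enumerate}

\subsection{Some results of forcing theory}

By \cite{BCL,LC05}, there are a maximal isotopy $(f_t)$ from the identity to $f$, with fixed point set $Z\ne\emptyset$, and an oriented foliation $\F$ of $S\setminus Z$ that is \emph{transverse to the isotopy}. This means that for each $z\notin Z$, the path $(f_t(z))$ is homotopic in $S\setminus Z$, with fixed ends, to a path crossing the leaves from left to right. Paths crossing the leaves in this way are called \emph{transverse}. Concatenating them along an orbit segment gives its \emph{transverse trajectory}.

Let $\Delta\supset Z$ be the interior of a closed disc, and let $X$ be the component of $S\setminus Z$ containing $S\setminus\Delta$. The isotopy preserves $S\setminus X\subset\Delta$, so the lifted orbits of this set have bounded diameter, and we ignore them. By \cite{Whi}, the leaves in $X$ are the orbits of a continuous flow of $S$ that fixes $S\setminus X$.

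Let $\wh X$ be the universal cover of $X$, and let $(\hat f_t)$ be the lifted isotopy, with $\hat f=\hat f_1$. A leaf $\phi$ of $\wh X$ is a properly embedded line, with left side $L(\phi)$ and right side $R(\phi)$, and $\hat f(\ol{R(\phi)})\subset R(\phi)$.

Two transverse paths of $\wh X$ \emph{intersect $\F$-transversally} if they have subpaths meeting a common leaf, and going from leaves $\phi_1$, $\phi_2$ to leaves $\phi_1'$, $\phi_2'$ respectively, such that $\ol{L(\phi_1)}$, $\ol{L(\phi_2)}$, $\ol{R(\phi_1')}$, $\ol{R(\phi_2')}$ are pairwise disjoint and come in this cyclic order or in the reverse one. For transverse paths of $\Hy$, we write $\xi\tr\zeta$ if some lifts to $\wh X$ intersect $\F$-transversally. This property passes from subpaths to the paths containing them.

A transverse path of $\Hy$ is \emph{admissible} if one of its lifts only meets leaves that are met by a single lifted transverse trajectory. Subpaths of admissible paths are admissible. The next statement gathers \cite[Propositions 20 and 23]{LCT1} and \cite[Theorem M]{LCT2}; see also \cite[Section 9]{GM}.

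\begin{theorem}[Le Calvez--Tal]\label{LCT}
Let $\xi,\zeta,\eta:[0,1]\to\Hy$ be admissible.
\begin{enumerate}
\item If $\xi\tr\zeta$ at $\xi(t)=\zeta(s)$, then $\xi[0,t]\,\zeta[s,1]$ is admissible.
\item If $T\in\Gamma$ and $\eta\tr T\eta$ at $\eta(t)=T\eta(s)$, with $s<t$, then for every $n\ge0$ the following path is admissible:
\[\eta[0,s]\ \Big(\prod_{k=0}^{n-1}T^k\eta[s,t]\Big)\ T^{n-1}\eta[t,1].\]
\item In the situation of 2., $f$ has positive entropy, and $\tf^q(z)=Tz$ for some $z\in\Hy$ and $q\ge1$.
\end{enumerate}
\end{theorem}

The operation in 2.\ is called \emph{erasing the loop} if $n=0$, and \emph{repeating the loop} if $n\ge2$. We detect $\F$-transverse intersections by algebraic intersection numbers, as in \cite[Section 10.2]{GM}.

\begin{lemma}\label{LemCrit}
Let $\xi$ and $\zeta$ be transverse paths of $\Hy$, each disjoint from the leaves through the endpoints of the other. If $\xi\cdot\zeta\neq0$, then $\xi\tr\zeta$.
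\end{lemma}

\begin{proof}
Some lifts to $\wh X$ have nonzero intersection number, so they meet a common leaf. Neither meets an extreme leaf of the other, so the four half-planes bounded by the extreme leaves are pairwise disjoint. They alternate because the intersection number is nonzero.
\end{proof}

\section{A tame transverse foliation}\label{SecTame}

In this section we modify $\F$ to control the size of its leaves. We first need to know that transverse paths near $Z$ can be kept inside $\Delta$. For statements of this type under further assumptions on $Z$, see \cite{LC08,KT}.

\begin{lemma}\label{LemLocal}
There is a compact set $K\subset X$ such that, for $z\in X\setminus K$, the transverse path from $z$ to $f(z)$ can be chosen in $\Delta$.
\end{lemma}

\begin{proof}
For $y\in\wh X$, let $\beta_y$ be the path $t\mapsto\hat f_{1-t}^{-1}(y)$, which goes from $\hat f^{-1}(y)$ to $y$. Crossings of leaves from left to right are counted positively. Let $w\in\wh X$, with leaf $\phi$ and positive half-leaf $\phi_w^+$. We call \emph{strip} the closed region between $\phi$ and $\hat f(\phi)$. For $y$ outside the strip, $\beta_y\cdot\phi=0$.

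The number $\beta_y\cdot\phi_w^+$ is the degree at $y$ of the proper map $(p,t)\mapsto\hat f_t(p)$ defined on $\phi_w^+\times[0,1]$. Glue to this map a homotopy from $(\hat f_t(w))$ to another path $\tau$ with the same ends. The new degree $i_\tau$ is locally constant off $\phi_w^+\cup\tau\cup\hat f(\phi_w^+)$, and equals $\beta_y\cdot\phi^+_w$ off the image of the homotopy. We claim that
\begin{equation}\label{EqIndex}
i_\tau=0\text{ on }L(\phi)\text{ if }\tau\subset\ol{R(\phi)},\qquad
i_\tau=0\text{ on }R(\hat f\phi)\text{ if }\tau\subset\ol{L(\hat f\phi)}.
\end{equation}

In each case, $i_\tau$ is constant on the given set, and its value does not depend on $\tau$. Taking for $\tau$ a cross-cut of the strip shows that the two values are equal; call them $e(w)$. The function $e$ is locally constant. Indeed, take $y$ on the left of all leaves near $w$, with $w\notin\beta_y$. For $w'$ close to $w$, the half-leaves $\phi_w^+$ and $\phi^+_{w'}$ and a short arc form a line that does not separate the ends of $\beta_y$, unless $w$ and $w'$ share a leaf. In both cases $\beta_y\cdot\phi_w^+=\beta_y\cdot\phi_{w'}^+$. Moreover $\tau$ can be chosen transverse and continuous in $w'$. So $e$ is constant.

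Some half-leaf of $X$ is contained in $\ol\Delta$. To see this, take points of $X$ tending to $Z$. If their positive half-leaves all leave $\Delta$, then the exit times tend to infinity, and a limit of exit points has its negative half-leaf in $\ol\Delta$. A lift of this half-leaf, starting at some $w$, lies in the closure of one component of the preimage of $\Delta\cap X$. This component has infinitely many translates, which form a locally finite family. Hence there are points $y$, outside any given compact set, such that $\beta_y$ and $\beta_{\hat f^{-1}(y)}$ miss it. We can assume that $y$ or $\hat f^{-1}(y)$ is outside the strip, and we get $e(w)=0$. This proves \eqref{EqIndex}.

For $w$ over $\partial\Delta$ we use two paths $\tau$: a transverse path from $w$ to $\hat f(w)$, and the image by $\hat f$ of a transverse path from $\hat f^{-1}(w)$ to $w$. By compactness, all the homotopies can be chosen over a compact set $K_1\subset X$. Enlarge $K_1$ so that $\beta_y$ lies over $\Delta$ when $y$ is not over $K_1$. Let $V$ be the component of the preimage of $\Delta\cap X$ containing $\beta_y$; it is a plane. Let $\psi$ be a leaf of $V$, contained in a leaf $\phi$ of $\wh X$. The finite ends of $\psi$ lie over $\partial\Delta$. So by \eqref{EqIndex}, $\beta_y\cdot\psi=0$ whenever $y$ is neither over $K_1$ nor in the strip of $\phi$.

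Choose $K$ such that, for $\hat z$ not over $K$ and $y=\hat f(\hat z)$, no point of $\beta_y$ is over $K_1$. If $y$ is inside the strip, move it backwards along $\beta_y$ until it reaches the boundary. The number $\beta_y\cdot\psi$ stays constant, and then drops by $0$ or $1$ when $y$ leaves the strip. So $\beta_y\cdot\psi\ge0$ in all cases. This applies to nearby points as well, and $\hat z$ and $y$ are not on the same leaf. Hence no leaf of $V$ has $\hat z$ in its closed right side and $y$ in its closed left side.

Finally, the set of points reached from $\hat z$ by transverse paths of $V$ is open, saturated, and lies on the right of each of its boundary leaves. Therefore it contains $y$.
\end{proof}

Perturbations of transverse foliations were used for other purposes in \cite{LR}. The one we need is the following.

\begin{proposition}\label{PropTame}
The transverse foliation $\F$ can be chosen so that there exist
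\begin{itemize}[nosep]
\item a class of transverse paths of $\Hy$, called \emph{regular}, which is stable under $\Gamma$, restriction and concatenation;
\item finitely many compact annuli of $X$, each with a chosen closed leaf inside it that is not contractible in $S$; their lifts are called \emph{collars} and \emph{barriers} respectively;
\item finitely many compact leaf segments, whose lifts are called \emph{marks};
\end{itemize}
and a constant $C_0$, with the following properties.
\begin{enumerate}[label=(T\arabic*),start=0]
\item\label{T0} Every orbit segment has a regular transverse trajectory whose steps have diameter at most $C_0$ and whose projection to $S$ has finitely many multiple points.
\item\label{T1} Every leaf in $\Hy$ is the union of a connected set of diameter at most $C_0$ and of at most two half-leaves, each contained in a collar.
\item\label{T2} If $\eta$ is regular, $\eta(t)$ is in a collar, and both $\eta[0,t]$ and $\eta[t,1]$ have diameter larger than $C_0$, then $\eta$ crosses the barrier of this collar within $C_0$ of $\eta(t)$.
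\item\label{T3} A regular path of diameter at least $C_0$ meets a mark, and contains a point that lies in no collar.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Regular paths.} Every continuous flow of a compact surface is topologically equivalent to a $C^1$ flow \cite{Gut}. So we can choose a smooth structure for which our flow is $C^1$, and measure angles with an auxiliary metric. Call a path regular if it is piecewise $C^1$, and its angle with the leaves lies in $(0,\pi)$ everywhere and in $[\theta,\pi-\theta]$ outside $\Delta$. A transverse path from $z$ to $f(z)$ can be taken piecewise linear in flow boxes, and it serves for nearby points after a small change at its ends. By Lemma~\ref{LemLocal}, compactness of $K$ and general position, \ref{T0} holds if $\theta>0$ is small.

\medskip
\emph{Boxes.} Let $Q$ be the complement of an open disc slightly larger than $\Delta$. Paths avoiding $Q$ have bounded lifts. Choose finitely many disjoint closed flow boxes outside $\ol\Delta$ such that every point of $Q$ reaches, in bounded time, a fixed compact part of the interior of their entry sides. Cut each of them into four successive layers. In the first two layers, place disjoint thin flow boxes whose interiors together meet all the leaves of the big box, except in a small margin. Do the same in the last two layers. From now on, \emph{box} means one of these thin boxes $B_i=J_i\times[0,1]$.

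Fix a smooth step function $\chi$ from $0$ to $1$. Given diffeomorphisms $h_i$ of $J_i$ equal to the identity near the endpoints, replace the leaves in $B_i$ by the curves
\[u\longmapsto\big(s+\chi(u)(h_i(s)-s),\,u\big).\]
If the intervals $J_i$ are short enough, the next two properties hold for all choices of the $h_i$, and persist when the endpoints of the $J_i$ are slightly moved. First, the new leaves make an angle less than $\theta/2$ with the old ones. So regular paths remain transverse, and the new foliation is transverse to the isotopy. Second,
\begin{equation}\label{EqTwo}
\text{new leaf segments passing through at most one of the boxes have bounded lifts.}
\end{equation}

\medskip
\emph{Choice of the $h_i$.} In this step we use the old leaves. Call an endpoint $e$ of $J_i$ \emph{good} if the negative half-leaf of $(e,0)$ meets the interior of the exit side of some box. This is an open condition on the endpoints. Move them slightly so that the number of good ones is locally maximal. There are then two cases for a point $b$ of the interior of $J_i$ close to $e$.
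\begin{itemize}[nosep]
\item If $e$ is good, the negative half-leaf of $(b,0)$ first meets a box at a point that tends to some point $q(e)$ of an exit side when $b\to e$. The corresponding leaf segments converge too.
\item If $e$ is not good, this half-leaf meets no other box, and meets $B_i$ only between $e$ and $b$. Otherwise, replacing $e$ by $b$ and moving the other endpoints slightly outwards would give one more good endpoint.
\end{itemize}
The first hitting map from exit sides to entry sides is injective, so only finitely many points are sent to endpoints. We can thus choose $t_i$ in the interior of $J_i$, with $(t_i,1)$ distinct from all the $q(e)$, such that either the positive half-leaf of $(t_i,1)$ first meets a box in the interior of its entry side, or the positive half-leaves of all nearby points meet no box. Let $\varepsilon$ be small. Take $h_i$ sending the complement of the $\varepsilon$-neighbourhood of $\partial J_i$ into $[t_i-\varepsilon,t_i+\varepsilon]$.

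\medskip
\emph{Proof of \ref{T1}.} A passage of a new leaf through the interior of $B_i$ is \emph{central} if it exits in $[t_i-\varepsilon,t_i+\varepsilon]$, and \emph{lateral} otherwise. A lateral passage enters within $\varepsilon$ of the endpoint lying on the same side of $t_i$ as its exit point.

After a central passage through $B_i$, either there is no further passage, or the next one is central, goes through a box determined by $i$, and is reached along a segment close to a fixed one. Consequently, all passages before a lateral one are lateral. Consider a lateral passage entering near $e$. If $e$ is not good, the whole negative half-leaf passes through one box only, and is bounded by \eqref{EqTwo}. If $e$ is good, the previous passage enters near an endpoint determined by $e$, and the segment between the two passages is close to a fixed one.

So, apart from a piece of bounded lifted diameter, a leaf consists of at most one negative half-leaf running through a cycle of endpoints, and at most one positive half-leaf running through a cycle of points $t_i$. For a cycle of the second kind, the return map sends the \emph{section} $[t_i-\varepsilon,t_i+\varepsilon]$ into itself. For a cycle of the first kind, the backward return map extends continuously to $e$, and sends the section $\{s\in J_i\mid |s-e|\le\varepsilon\}$ into itself. In both cases the leaf segments from the section to its first return form a compact annulus containing a closed leaf. If this leaf is contractible, the annulus has bounded lifts and we discard it. The other annuli give the collars, and \ref{T1} follows.

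\medskip
\emph{Proof of \ref{T2} and \ref{T3}.} A transverse path can leave the part of a collar lying on the left of its barrier only through the barrier or a lifted section, because the rest of the boundary consists of leaf segments that it can only cross inwards. So it meets the barrier or a section within a bounded distance. The sections have size $O(\varepsilon)$ and lie outside $\ol\Delta$. By the angle condition, a regular path meeting a section on the left of the barrier crosses the barrier just afterwards. The part on the right is treated in the same way, in negative time. This gives \ref{T2}.

A regular path of large diameter contains an arc of definite length, outside $\Delta$, through a point of $Q$. By the angle condition and compactness of $Q$, all such arcs meet a fixed finite family of leaf segments. When $\varepsilon\to0$, the annuli shrink to finitely many fixed curves making angles at most $\theta/2$ with the old leaves. So for small $\varepsilon$ their union contains no such arc.
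\end{proof}

We fix this foliation. A barrier $c$ is a line of $\Hy$ that transverse paths cross at most once, and $\tf(\ol{R(c)})\subset R(c)$. Its \emph{axis} is the geodesic with the same ends. Two barrier axes never cross. We enlarge $C_0$ so that marks have diameter at most $C_0$ and each collar lies within $C_0$ of its axis.

A point is \emph{free} if it lies in no collar. By \ref{T3}, the endpoints of a long regular path can be made free by removing two pieces of diameter at most $C_0$. By \ref{T1}, two free points of the same leaf are at distance at most $C_0$. The leaf of a free point $x$ is contained in its \emph{shadow} $O(x)$, defined as the $C_0$-neighbourhood of the union of $x$ and of the barrier axes at distance at most $2C_0$ from $x$.

Start from a trajectory given by \ref{T0} and, as long as the current path $\eta$ satisfies $\eta\tr\eta$, erase a corresponding loop. This stops after finitely many steps and does not change the endpoints. We call \emph{reduced} any subpath of a path so obtained. A reduced path $\eta$ is regular and admissible, and does not satisfy $\eta\tr\eta$. Any two of its points, taken in order, are within $C_0$ of $z$ and $\tf^n(z)$ for some $z$ and some $n\ge0$.

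\section{Paths without transverse self-intersection}\label{SecSimple}

A transverse path $\eta$ of $\Hy$ is \emph{$\F$-simple} if there is no $T\in\Gamma$ with $\eta\tr T\eta$. We show that such paths stay close to geodesics, except for excursions along finitely many closed geodesics. The next lemma replaces the Poincar\'e--Bendixson argument. Its proof uses the study of the band of a transverse loop, as in \cite{LCT2,GLP}.

\begin{lemma}\label{LemLoop}
Let $Y$ be $\Hy$ or its quotient by a cyclic subgroup of $\Gamma$, and let $\eta$ be the projection to $Y$ of an $\F$-simple path. Suppose that $\eta(s)$ and $\eta(t)$ are on the same leaf, with $s<t$, and let $\ell$ be the loop formed by $\eta[s,t]$ and a segment of this leaf. If the leaves through the endpoints of $\eta$ miss $\eta[s,t]$, then $\eta\cdot\ell\ne0$.
\end{lemma}

\begin{proof}
Deform $\ell$ along the leaves into a transverse loop. Lift it to a line $\hat\ell$ of $\wh X$, invariant under the corresponding deck transformation $h$, and let $B$ be the union of the leaves meeting $\hat\ell$. The endpoints of the lifts of $\eta$ are outside $B$. So a lift that meets $B$ does so during one interval of time, entering through a boundary leaf and leaving through another one. Each of these two leaves lies on the left or on the right of $\hat\ell$. The number $\eta\cdot\ell$ counts, with signs and modulo $h$, the lifts that change sides.

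Let $\hat\eta$ be the lift that meets a full period of $B$ during $[s,t]$. Let $\phi_-$ and $\phi_+$ be its entry and exit leaves, and suppose that they lie on the same side. The boundary leaves on this side are totally ordered by the positions on $\hat\ell$ of disjoint access arcs. Large powers of $h$ push any such arc beyond any other one. Hence $h$ moves both $\phi_-$ and $\phi_+$ strictly forwards. The leaf of $\hat\eta(t)$ is met by $\hat\eta$ and $h\hat\eta$, so it separates $\phi_-,h\phi_-$ from $\phi_+,h\phi_+$. The four leaves thus come in the order $\phi_-,h\phi_-,\phi_+,h\phi_+$. So $\hat\eta$ and $h\hat\eta$ intersect $\F$-transversally, which is excluded.

Therefore $\hat\eta$ changes sides, say from left to right. Any other lift meeting $B$ has a translate by a power of $h$ that shares a leaf of $B$ with $\hat\eta$. If it went from right to left, it would intersect $\hat\eta$ $\F$-transversally. So all the terms of $\eta\cdot\ell$ have the same sign, and one of them is nonzero.
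\end{proof}

\begin{proposition}\label{PropShort}
There exist a finite family $\Sh$ of closed geodesics, whose lines include the barrier axes, and a constant $C_1$, with the following property. For every point $z$ of a regular $\F$-simple path from $x$ to $y$, some line of $\Sh$ passes within $C_1$ of $z$, and either separates $x$ from $y$ or passes within $C_1$ of one of them.
\end{proposition}

\begin{proof}
We may assume that $x$ and $y$ are free and far from $z$. By \ref{T3} and the pigeonhole principle, before leaving a ball of bounded radius around $z$, the path $\eta$ meets two marks $\sigma$ and $T\sigma$ with $T\neq1$, at times $s<t$. As $T$ moves $z$ by a bounded amount, its axis $A$ passes at bounded distance from $z$ and projects into a fixed finite family of closed geodesics.

If $\eta[s,t]$ meets a collar, then by \ref{T2} the path crosses a barrier near $z$. This barrier separates $x$ from $y$, and its axis is the desired line. Otherwise, the set $\bigcup_kT^k\eta[s,t]$ consists of free points and lies at bounded distance from $A$. If $x$ and $y$ are far from $A$, their leaves miss this set, and Lemma~\ref{LemLoop} in $\Hy/\langle T\rangle$ shows that $A$ separates them.
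\end{proof}

\begin{corollary}\label{CorFinger}
There is $C_2$ with the following property. Let $z$ be a point of a regular $\F$-simple path from $x$ to $y$, and let $z'$ be its projection to $[x,y]$. If $d(z,z')>C_2$, then $z$ belongs to a subpath whose two endpoints are within $C_2$ of $z'$, and which stays within $C_1$ of a single line $A$ of $\Sh$. This line separates $x$ from $y$ or passes within $C_1$ of one of them.
\end{corollary}

\begin{proof}
The lines given by Proposition~\ref{PropShort} pass within $C_1$ of $[x,y]$. So the line attached to a point $p$ runs along the segment from $p$ to its projection on $[x,y]$. By \ref{G1}, there is $r$ such that two nearby points of the path at distance at least $r$ from $[x,y]$ have the same line. Take the maximal subpath around $z$ staying at distance at least $r$ from $[x,y]$. All its points have the same line $A$, and stay near the ray of $A$ that leaves $[x,y]$ near $z'$. Its endpoints are at distance $r$ from $[x,y]$, hence at bounded distance from $z'$.
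\end{proof}

We call such a subpath a \emph{finger along $A$}, with \emph{base} $z'$, \emph{tip} $z$ and \emph{depth} $d(z,z')$.

\section{Creation of periodic orbits}\label{SecCreat}

In this section we single out the minimal sets that are really followed by trajectories, and we show that crossing one of them several times creates periodic orbits. We denote by $\Pi$ the closure of the set of unoriented periodic axes.

\begin{definition}
A minimal set $M$ is \emph{exceptional} if its leaves are barrier axes. It is \emph{active} if $M\subset\D(f)$ and if either $M$ is exceptional, or there is $C_M$ such that every segment of a leaf of $M$ is $C_M$-followed by a reduced path. In the exceptional case we set $C_M=C_0$.
\end{definition}

An unoriented geodesic is called active if one of its orientations is a leaf of an active set. Periodic axes are active. More generally, passing to subpaths gives:
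\begin{enumerate}[label=(A)]
\item\label{Act} If a sequence of segments, all $C$-followed by reduced paths, converges to a complete geodesic, then every minimal set in the orbit closure of this geodesic is active.
\end{enumerate}
As $\Sh$ is finite, we can therefore fix $D>C_2$ such that \emph{every finger of depth more than $D$ of a reduced $\F$-simple path runs along an active line}.

\begin{definition}
Let $w$ be a leaf of an active set $M$. A point $x$ is \emph{clear of $w$} if it is free, if $d(x,w)>C_M+C_0+2$, and if no barrier axis within $2C_0$ of $x$ crosses $w$. A regular path \emph{crosses $w$ cleanly} if its endpoints are clear of $w$ and separated by $w$.
\end{definition}

\begin{lemma}\label{LemClean}
Let $w$ be a leaf of a non exceptional active set $M$, and let $\xi$ cross $w$ cleanly. There is $L$ such that $\xi\tr\zeta$ for every regular path $\zeta$ that stays within $C_M+1$ of $w$, and whose endpoints are free and project to $w$ before $w(-L)$ and after $w(L)$ respectively.
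\end{lemma}

\begin{proof}
We apply Lemma~\ref{LemCrit}. For large $L$ we have $\xi\cdot\zeta=\pm1$. Only finitely many barrier axes pass near $\xi$, and none is asymptotic to $w$ by \ref{G1}. So for large $L$, the shadows of the endpoints of $\zeta$ miss $\xi$.

Let $x$ be an endpoint of $\xi$. The bounded part of its leaf is too far from $w$ to meet $\zeta$. The rest lies in collars whose axes do not cross $w$. For large $L$, both endpoints of $\zeta$ are far from such a collar and on the same side of it. So $\zeta$ does not cross its barrier, and misses the collar by \ref{T2}.
\end{proof}

\begin{proposition}\label{PropClose}
Let $w_0,\dots,w_3$ be leaves of an active set $M$, no two of which share an endpoint. Let $\xi$ be an admissible path with successive disjoint subpaths $\xi_0,\dots,\xi_3$, such that $\xi_k$ crosses $w_k$ cleanly. Then $f$ has positive entropy, and $\Pi$ contains a geodesic joining an end of $w_1$ to an end of $w_2$. If $M$ is not exceptional, then $\xi_0$ and $\xi_3$ are not needed.
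\end{proposition}

\begin{proof}
\emph{First case: $M$ is not exceptional.} By minimality, there are $t_n\to+\infty$ and $U_n\in\Gamma$ such that $U_n^{-1}w_2(t_n+\cdot)$ tends to $w_1$. Fix $n$ large, and let $\zeta$ be a reduced path that $C_M$-follows $w_2[-t_n,2t_n]$. By Lemma~\ref{LemClean}, it has successive subpaths $\zeta_2$ and $\zeta_1$ with $\xi_2\tr\zeta_2$ and $U_n\xi_1\tr\zeta_1$. Switching from $\xi$ to $\zeta$ at the first of these intersections gives an admissible path $\omega$ containing both $\xi_1$ and $\zeta_1$. Hence $\omega\tr U_n\omega$. By Theorem~\ref{LCT}, the entropy is positive and the axis of $U_n$ is periodic. As $U_nw_1(0)\to w_2(+\infty)$ and $U_n^{-1}w_2(0)\to w_1(-\infty)$, we conclude by \ref{G2}.

\medskip
\emph{Second case: $M$ is exceptional.} Here there may be no $\F$-transverse intersection to start from. We adapt an argument of Lellouch \cite{Lel}, also used in \cite[Section 10.4]{GM}. The path $\xi$ successively crosses lifts $c_0,\dots,c_3$ of one closed leaf, with axes $w_0,\dots,w_3$. Set $L_0=\ol{L(c_0)}$ and $R_3=\ol{R(c_3)}$. Let $T$ generate the stabiliser of $w_1$ and translate from $w_1^-=w_1(-\infty)$ to $w_1^+=w_1(+\infty)$. We first show that, for all large $j$, some orbit goes from $L_0$ to $T^jR_3$.

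As $\xi$ is admissible, $\tf^n(L_0)$ meets $R_3$ for some $n\ge1$. Join $L_0$ to $R_3$ by an arc $a\subset\tf^n(L_0)$ and by an arc $a'\subset\tf^{-n}(R_3)$, and set
\[W=L_0\cup a\cup R_3,\qquad W'=T^j(L_0\cup a'\cup R_3).\]
Take $j$ so large that $L_0$, $R_3$, $T^jL_0$ and $T^jR_3$ have disjoint closures in the closed disc. The closures of $W$ and $W'$ both separate $w_1^-$ from $w_1^+$. As $w_1$ is a direction of $f$, there is a point $x$ in the component of $w_1^-$ for $W$ with an iterate $y=\tf^m(x)$, $m\ge0$, in the component of $w_1^+$ for $W'$. Then $\tf^m(W)$ separates $y$ from $w_1^+$, so it meets this last component. It is connected and has the same points at infinity as $W$, which lie in the component of $w_1^-$ for $W'$. Hence $\tf^m(W)$ meets $W'$, and so
\[\big(\tf^{m+n}(L_0)\cup R_3\big)\cap\big(T^jL_0\cup\tf^{-n}(T^jR_3)\big)\neq\emptyset.\]
The four half-planes are disjoint, the left ones are backward invariant and the right ones are forward invariant. The only possibility is that $\tf^{m+2n}(L_0)$ meets $T^jR_3$, as announced.

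We thus get an admissible path $\omega$ crossing $c_0$, $c_1$, $T^jc_2$ and $T^jc_3$. Let $V\in\Gamma$ send $c_1$ to $c_2$, and set $k=\lfloor j/2\rfloor$ and $U=T^jVT^{-k}$. A subpath of $\omega$ goes from $c_0$ to $T^jc_2$ across $c_1$. A subpath of $U^{-1}\omega$ goes from $T^kV^{-1}c_1$ to $T^kV^{-1}c_3$ across $c_1$. For large $j$, these four extreme barriers bound disjoint half-planes, which alternate. Each subpath misses the extreme barriers of the other, since they do not separate its endpoints. By Lemma~\ref{LemCrit}, $\omega\tr U^{-1}\omega$. So the entropy is positive, and the axes of $U$ and of its conjugate $VT^{j-k}$ are periodic. By \ref{G2}, the axis of $VT^{j-k}$ tends to the geodesic from $w_1^-$ to $Vw_1^+$, which is an end of $w_2$.
\end{proof}

\begin{lemma}\label{LemAlong}
Let $M$ and $M'$ be active sets that cross, with $M'$ non exceptional. Let $w'$ be a leaf of $M'$ and let $C>0$. There are $\theta_0>0$ and $L$ such that every regular path $C$-following a segment of $w'$ of length $L$ has a subpath crossing cleanly some leaf of $M$, which meets this segment at an angle at least $\theta_0$.
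\end{lemma}

\begin{proof}
By minimality of $M'$, crossings with leaves of $M$ at angles at least some $\theta_0$ occur with bounded gaps along $w'$. Take such a leaf $w$ near the middle of the segment, and make the endpoints of the path free. They are far from $w$, on opposite sides. The projection of $w$ to $w'$ is bounded. So a barrier axis passing near an endpoint and crossing $w$ would stay close to $w'$ over a length close to $L/2$. For large $L$ this contradicts \ref{G1}.
\end{proof}

\begin{corollary}\label{CorChaos}
If two active sets, possibly equal, cross, then they are contained in a chaotic piece and $f$ has positive entropy.
\end{corollary}

\begin{proof}
Call them $M$ and $M'$. Barrier axes do not cross, so we may assume that $M'$ is not exceptional. Apply Lemma~\ref{LemAlong} and Proposition~\ref{PropClose} to a reduced path following a long segment of a leaf $w'$ of $M'$. We get positive entropy, and a geodesic of $\Pi$ joining ends of two leaves $w_1,w_2$ of $M$. By minimality, all the leaves of $M$ belong to $\Pi$. Taking $w_1$ and $w_2$ near the two ends of $w'$, we see that $w'\in\Pi$ too. So two crossing leaves of $M$ and $M'$ are limits of crossing periodic axes, and hence lie in one lift of a chaotic piece.
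\end{proof}

\section{Bounded crossing numbers}\label{SecBound}

This section contains the main estimate: an orbit segment crosses only boundedly many times the curves that avoid the active sets.

\subsection{Setting}

Call an active set \emph{isolated} if it crosses no active set, itself included. The isolated sets project to pairwise disjoint or equal minimal laminations, so there are finitely many of them. We call \emph{pieces} the chaotic pieces and the subsurfaces $\Sigma(\lambda)$ filled by the non closed isolated laminations $\lambda$. By \ref{G3}, the pieces have disjoint interiors, and these interiors miss the isolated closed geodesics.

Let $\A$ be the finite family of closed geodesics formed by the boundary curves of the pieces, the isolated closed geodesics, and a filling system of each remaining open subsurface of $S$. By Corollary~\ref{CorChaos}, no active set crosses $\A$. Each component of the complement of the lines of $\A$ is the interior of a lift of a piece, or is bounded, or stays at bounded distance from a lift of a boundary curve or of an isolated closed geodesic.

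Let $\W$ be the finite family of active sets formed by the isolated ones, the active members of $\Sh$, and finitely many periodic geodesics filling each chaotic piece. Up to orientation, an active set that is not in $\W$ is non exceptional and crosses a member of $\W$.

Orient the curves of $\A$. Let $\delta(p,q)$ be the number of lines of $\A$ whose closed left side contains exactly one of the points $p$ and $q$. This is a $\Gamma$-invariant pseudo-distance, bounded by a multiple of $d+1$. It is additive along geodesic segments, and vanishes on each active leaf.

\begin{theorem}\label{ThBound}
The numbers $\delta(x,\tf^n(x))$, for $x\in\Hy$ and $n\in\Z$, are bounded.
\end{theorem}

We first check that shadows are harmless.

\begin{lemma}\label{LemShadow}
There is $C_3$ such that, for any two points $x$ and $z$ of a reduced path, in either order:
\begin{enumerate}[nosep]
\item if $a$ is a non active barrier axis within $2C_0$ of $x$, then every segment from a point of $a$ to a point of $[x,z]$ passes within $C_3$ of $x$;
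\item $\delta(z,O(x))\ge\delta(z,x)-C_3$;
\item if $x$ is free and $w$ is a leaf of $\W$ with $\delta(z,w)<\delta(z,x)-C_3$, then $x$ is clear of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $a$ is not active, neither of its orientations is a direction of $f$. So $[x,z]$ stays close to $a$ only over a bounded length, and 1.\ follows from the thinness of triangles. If $a$ is active, $\delta$ vanishes on it. These two cases and the additivity of $\delta$ give 2. As $\W$ is finite, 2.\ implies 3.\ after enlarging $C_3$.
\end{proof}

\subsection{The case of $\F$-simple paths}

\begin{lemma}\label{LemSimple}
There is $L_0$ such that, if a reduced $\F$-simple path goes from $x$ to $y$, then every subsegment of $[x,y]$ of $\delta$-length at least $L_0$ crosses a leaf of $\W$.
\end{lemma}

\begin{proof}
Suppose not. We get such paths $\eta_k$ from $x_k$ to $y_k$, and segments $I_k'\subset[x_k,y_k]$ that cross no leaf of $\W$ and whose $\delta$-lengths tend to infinity. Let $I_k$ be the middle third of $I'_k$ for $\delta$. For large $k$, a leaf of $\W$ at bounded $\delta$-distance from $I_k$ can neither separate $x_k$ from $y_k$ nor pass near one of them, because $\delta$ vanishes on this leaf.

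By Corollary~\ref{CorFinger} and the choice of $D$, it follows that every point of $\eta_k$ projecting into $I_k$ is within $D$ of $I_k$. So every subsegment of $I_k$ is $D$-followed by a subpath of $\eta_k$.

We claim that $I_k$ crosses the lines of $\A$ with bounded gaps. A gap between two consecutive crossings is not inside a lift of a piece, since it would cross a leaf of $\W$ by \ref{G3}. So if the gaps were unbounded, then along a subsequence the paths $\eta_k$ would follow longer and longer segments of lifts $b_k$ of one curve $b$ of $\A$. By \ref{Act}, $b$ is active. It is crossed by no active set, so it belongs to $\W$. By \ref{T3}, while following $b_k$ the path $\eta_k$ meets two marks $\sigma$ and $T\sigma$, at times $s<t$, where $T\ne1$ preserves $b_k$. Make $x_k$ and $y_k$ free. By Lemma~\ref{LemShadow}, their leaves miss the set $\bigcup_jT^j\eta_k[s,t]$, which lies at bounded distance from $b_k$. Lemma~\ref{LemLoop} then shows that $b_k$ separates $x_k$ from $y_k$. This contradicts the first paragraph and proves the claim.

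Up to $\Gamma$ and to a subsequence, the segments $I_k$ converge to a geodesic along which $\delta$ grows at least linearly, uniformly in the starting point. A minimal set in its orbit closure therefore crosses $\A$. But this set is active by \ref{Act}, a contradiction.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{ThBound}]
Fix $L$ much larger than all the constants met so far. We will contradict the following fact.
\begin{enumerate}[label=($\ast$)]
\item\label{Star} No geodesic of $\Pi$ joins ends of two active leaves $w$ and $w'$ with $\delta(w,w')\ge L$.
\end{enumerate}
Indeed, such a geodesic would cross a line of $\A$, and so would some periodic axis.

Suppose that the theorem fails. Take a reduced path $\eta$, starting at a free point $x_0$, whose endpoints are very far apart for $\delta$. Let $x_i$ be a free point of $\eta$ near the first time where $\delta(x_0,\cdot)$ reaches $40iL$, and let $\eta_i$ be the subpath from $x_{i-1}$ to $x_i$. Let $J_i\subset\eta_i$ start when $\delta(x_0,\cdot)$ first reaches $(40i-20)L$, and stop when the $\delta$-distance to its starting point first reaches $L$. Then $J_i$ is at $\delta$-distance at least $18L$ from $x_{i-1}$ and $x_i$, and at least $36L$ from the other $J_j$. The number of indices $i$ is as large as we wish.

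If $J_i$ is $\F$-simple, then by Lemma~\ref{LemSimple} a leaf $w_i$ of $\W$ crosses the middle third, for $\delta$, of the segment joining its endpoints. Make these endpoints free, and apply Lemma~\ref{LemShadow} with $z\in J_i\cap w_i$. We get:
\begin{enumerate}[label=(\alph*)]
\item\label{a} $J_i$ crosses cleanly a leaf $w_i$ of $\W$.
\end{enumerate}
Otherwise $J_i\tr T_iJ_i$ at some point $\eta(t_i)=T_i\eta(s_i)$ with $s_i<t_i$, and $T_i\neq1$ because $\eta$ is reduced. The axis $A_i$ of $T_i$ is periodic, hence active. Translation lengths in $\Gamma$ are bounded below, so $[\eta(s_i),\eta(t_i)]$ passes at bounded distance from $A_i$. Thus $\delta(\eta(s_i),A_i)\le3L$, and all the paths $T_i^k\eta[s_i,t_i]$ stay within $\delta$-distance $5L$ of $A_i$. By Lemma~\ref{LemShadow}, the shadows of $x_{i-1}$ and $x_i$ are at $\delta$-distance more than $10L$ from $A_i$. One of the following holds:
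\begin{enumerate}[label=(\alph*),start=2]
\item\label{b} $A_i$ is a leaf $w_i$ of $\W$, and $\eta_i$ crosses it cleanly;
\item\label{c} $A_i$ is non exceptional and crosses a member of $\W$;
\item\label{d} $A_i$ is a leaf of $\W$, and $x_{i-1}$ and $x_i$ lie on the same side of it.
\end{enumerate}
By the pigeonhole principle, four indices are in the same case, with the same member $M$ of $\W$, and with the same side in case \ref{d}.

\medskip
\emph{Cases \ref{a} and \ref{b}.} The four leaves $w_i$ are pairwise at $\delta$-distance at least $L$, so they share no endpoint. Proposition~\ref{PropClose} contradicts \ref{Star}.

\medskip
In the two other cases, keep two indices $i<j$. Let $\omega$ be the admissible path obtained from $\eta$ by repeating $n$ times each of the loops $\eta[s_i,t_i]$ and $\eta[s_j,t_j]$. Let $\alpha$ and $\beta$ be the paths obtained in the same way from $\eta_i$ and $\eta_j$. Then $\omega$ contains $\alpha$ and $P\beta$, where $P=T_i^{n-1}$. Note that $\delta(A_i,PA_j)=\delta(A_i,A_j)\ge L$.

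\medskip
\emph{Case \ref{c}.} The repeated loops follow segments of $A_i$ and $PA_j$ whose lengths tend to infinity with $n$, with a constant that does not depend on $n$. By Lemma~\ref{LemAlong}, for large $n$ the path $\omega$ crosses cleanly two distant leaves of $M$ meeting $A_i$, and then two distant leaves of $M$ meeting $PA_j$. Again Proposition~\ref{PropClose} contradicts \ref{Star}.

\medskip
\emph{Case \ref{d}.} Let $T$ generate the stabiliser of $A_i$, and let $V\in\Gamma$ send $A_j$ to $A_i$ as oriented leaves of $M$. For any $m$, the four endpoints of $\alpha$ and $T^mV\beta$ lie on the same side of $A_i$. Each of these two paths consists of a repeated loop, which stays within $\delta$-distance $5L$ of $A_i$, and of two \emph{legs} leading to its endpoints. The legs are translates, by powers of $T$, of four fixed compact paths.

Attach to each leg the shadow of its endpoint, and the ray that starts from this endpoint and goes orthogonally away from $A_i$. The attached sets are at $\delta$-distance more than $10L$ from $A_i$, so they miss the repeated loops. They have bounded projections to $A_i$ by \ref{G1}. Choose $m$ such that the four enlarged legs have disjoint projections to $A_i$, with those of $\alpha$ alternating with those of $T^mV\beta$. The number of such $m$ tends to infinity with $n$.

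Each of the two paths then misses the shadows of the endpoints of the other. Once extended by the rays, they have alternating ends on $\partial\Hy$, and the rays add no intersection between them. So $\alpha\cdot T^mV\beta=\pm1$, and Lemma~\ref{LemCrit} gives $\omega\tr T^mVP^{-1}\omega$. Hence the conjugate $P^{-1}T^mV$ of $T^mVP^{-1}$ has a periodic axis. This shows that $T^kV$ has a periodic axis for infinitely many $k$. By \ref{G2}, $\Pi$ contains a geodesic joining an end of $A_i$ to an end of $A_j$, which contradicts \ref{Star}.
\end{proof}

\section{The structure theorem}\label{SecA}

To prove Theorem~\ref{ThA} of the introduction, it remains to study the pieces filled by laminations.

\begin{lemma}\label{LemLam}
Let $\lambda$ be a non closed isolated lamination. There is $R$ such that the endpoints $x$ and $y$ of a reduced path are never separated by two leaves $w_1,w_2$ of $\lambda$ that are at distance more than $R$ from $x$ and $y$ and more than $3R$ from each other.
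\end{lemma}

\begin{proof}
Otherwise, with $w_1$ the leaf nearer to $x$, the path contains a free point $z$ between $w_1$ and $w_2$, at distance more than $R$ from both. The segment $[x,z]$ crosses $w_1$, and $[z,y]$ crosses $w_2$. No active barrier axis crosses $\lambda$. If a non active one passed within $2C_0$ of $x$ or $z$ and crossed $w_1$, then $w_1$ would pass within $C_3$ of that point, by Lemma~\ref{LemShadow}. So for large $R$ the subpath from $x$ to $z$ crosses $w_1$ cleanly. In the same way, the subpath from $z$ to $y$ crosses $w_2$ cleanly.

By Proposition~\ref{PropClose}, some geodesic of $\Pi$ is asymptotic to $w_2$. So a periodic geodesic meets the interior of $\Sigma(\lambda)$, and crosses $\lambda$ by \ref{G3}. This is impossible since $\lambda$ is isolated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThA}]
Let $\Lambda_0$ be the union of the isolated laminations and of the boundary curves of pieces that are directions of $f$, from which we remove the boundary curves of chaotic pieces. It is a finite disjoint union of minimal laminations, it misses the interiors of the chaotic pieces, and $\Lambda_0\subset\Lambda(f)$. We first obtain the decomposition with $\Lambda_0$ in place of $\Lambda(f)$.

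Let $y=\tf^n(x)$; we may assume that $n>0$. By Theorem~\ref{ThBound}, the lines of $\A$ cut $[x,y]$ into boundedly many segments. Each one is bounded, or lies in a lift of a piece, or runs along a lift of a boundary curve or of an isolated closed geodesic. In the last case, either the curve belongs to $\Lambda_0$, or it bounds a chaotic piece, or it is not a direction of $f$, and then the segment has bounded length.

There remain the segments $[u,v]$ contained in a lift of some $\Sigma(\lambda)$. Let $u'$ be the last point of $[u,v]$ lying on a leaf of $\lambda$ within $R$ of $x$, or $u'=u$ if there is none. By convexity of the distance, $[u,u']$ is within $R$ of this leaf. Define $v'$ symmetrically, using $y$. If $u'$ does not come before $v'$, we are done. Otherwise, by Lemma~\ref{LemLam}, the leaves crossing the open segment $(u',v')$ are pairwise at distance at most $3R$. If there are such leaves, let $[u'',v'']$ be the smallest closed segment containing the crossing points. Its endpoints lie on two leaves at distance at most $3R$. So it splits into two segments, each at bounded distance from one of these leaves.

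What is left consists of at most two segments that cross no leaf. Each lies in an ideal polygon, or in the lift of a crown around a boundary curve of $\Sigma(\lambda)$. Outside a ball in the first case, and outside a bounded neighbourhood of the boundary line in the second, such a region is a disjoint union of thin spikes. So each of these segments splits into at most three segments, each bounded, or close to a leaf, or close to a boundary line. The last kind was treated above. This gives the decomposition.

A direction of $f$ is a limit of segments $[x,\tf^n(x)]$. Passing to the limit in the decomposition, each of its ends stays at bounded distance from a lift of a chaotic piece or of a leaf of $\Lambda_0$, and hence is asymptotic to it. It follows that every recurrent direction lies in a chaotic piece or in $\Lambda_0$. In particular $\Lambda_0=\Lambda(f)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorC}]
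Point 1.\ has just been proved. Two recurrent directions that cross must lie in the same chaotic piece, as the leaves of $\Lambda(f)$ cross neither each other nor the geodesics of the chaotic pieces. A chaotic piece contains crossing periodic geodesics, so the entropy is positive by Corollary~\ref{CorChaos}. This gives 2.

If $\gamma$ crosses a minimal subset of $\D(f)$, then the segments $[x,\tf^n(x)]$ approximating one of its leaves cross unboundedly many lifts of $\gamma$. Conversely, suppose that $\gamma$ crosses no periodic geodesic and no leaf of $\Lambda(f)$. By \ref{G3} it misses the interiors of the chaotic pieces. So its lifts never separate two points of a lifted chaotic piece or of a lifted leaf, and each segment of Theorem~\ref{ThA} crosses boundedly many of them.
\end{proof}

\section{Zero entropy homeomorphisms}\label{SecB}

In this section $f$ has zero entropy, and we prove Theorem~\ref{ThB} of the introduction. By Theorem~\ref{LCT}, the trajectories given by \ref{T0} are $\F$-simple, hence reduced. By Corollary~\ref{CorChaos}, there is no chaotic piece and all active sets are isolated. We may assume that $\Lambda(f)\neq\emptyset$, since otherwise $d(x,\tf^n(x))$ is bounded by Theorem~\ref{ThA}.

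\begin{lemma}\label{LemFew}
There is $N_1$ such that every trajectory lies at bounded distance from a union of at most $N_1$ lifted leaves of $\Lambda(f)$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be its endpoints. Theorem~\ref{ThA} handles the points within $D$ of $[x,y]$. The others lie in fingers along active lines of $\Sh$. These are lines of $\A$ and leaves of $\Lambda(f)$. Boundedly many of them pass within $C_1$ of $x$ or $y$, and boundedly many separate $x$ from $y$ by Theorem~\ref{ThBound}.
\end{proof}

An orbit can go far along a closed leaf and then come back, as in a Reeb component of a flow. We show that this happens a bounded number of times. Let $D'$ be a large constant. Call \emph{turn} a subpath having a point at distance more than $D'$ from the segment joining its endpoints.

\begin{proposition}\label{PropTurn}
If $D'$ is large enough, the number of disjoint turns of a trajectory is bounded.
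\end{proposition}

\begin{proof}
By Corollary~\ref{CorFinger}, each turn contains a finger of depth more than $D'$ along an active line of $\Sh$. By \ref{G1}, for large $D'$ this line is one of the $N_1$ leaves of Lemma~\ref{LemFew}. So it suffices to bound the number of disjoint fingers of this depth along one line $A$.

Let $T$ generate the stabiliser of $A$, and let $Y=\Hy/\langle T\rangle$. Modulo $T$, the number of marks within $C_1$ of $A$ is bounded by some $m$. Suppose that there are $2m+1$ fingers. By \ref{T3}, three of them meet the same mark in $Y$. Let $\phi$ be the leaf of $Y$ containing this mark. Let $\eta$ be a subpath of the trajectory that starts on $\phi$ in the first of these fingers and ends on $\phi$ in the third. It contains the second finger, which we call $\xi$.

\medskip
\emph{Returns to $\phi$.} The leaf $\phi$ is not closed, since a closed leaf separates $Y$ and is crossed at most once. Close $\eta$ by a segment of $\phi$. The index function of the resulting loop in the planar surface $Y$ is bounded, and it changes with the same sign each time $\phi$ crosses $\eta$. So $\eta$ meets $\phi$ finitely many times.

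Let $r$ be a subpath between two consecutive visits to $\phi$. If $r$ met another leaf twice, we would get a loop $\ell$ disjoint from $\phi$, with $r\cdot\ell\ne0$ by Lemma~\ref{LemLoop}. But $r$ can be closed along $\phi$, and two loops in an annulus have intersection number zero. So $r$ meets no other leaf twice, and closes up into a simple loop. This has two consequences. First, denoting by $\tilde\phi$ a lift of $\phi$, consecutive visits take place on leaves $T^k\tilde\phi$ whose indices $k$ differ by at most one. Second, the subpaths of $\xi$ that avoid $\phi$ have bounded diameter, because a subpath of large diameter meets some mark of $Y$ twice.

\medskip
\emph{Collars.} Suppose that $\xi$ meets a collar far from its base. By \ref{T2} it crosses the barrier. This barrier separates the endpoints of $\xi$, so it also passes near the base. By \ref{G1} its axis is $A$, and it projects to a closed leaf separating $Y$. This is impossible, as $\eta$ starts and ends on $\phi$. After shortening $\xi$ on both sides by a bounded depth, we can thus assume that all its points are free.

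\medskip
\emph{Conclusion.} By \ref{T1}, the free points of $T^k\tilde\phi$ lie within $C_0$ of $T^kp$, for a fixed point $p$. So the index $k$ of a visit of $\xi$ measures its position along $A$, up to a bounded error. From one end of $\xi$ to its tip, this index changes by a large amount, and then it comes back, always by steps of at most one. Let $k_0$ be the index at half depth. Consider the last visit to $T^{k_0}\tilde\phi$ before the tip and the first one after it. The subpath between them, closed by a leaf segment of diameter at most $C_0$, is a loop $\ell$ of $\Hy$ lying far from the base. The endpoints of $\xi$ can be joined by a short segment missing $\ell$, so $\xi\cdot\ell=0$. Their leaves miss this subpath by \ref{T1}. This contradicts Lemma~\ref{LemLoop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThB}]
By Proposition~\ref{PropTurn}, a trajectory can be cut into boundedly many subpaths containing no turn. Let $\eta$ be one of them, going from $p$ to $q$. It stays within $D'$ of $[p,q]$. For $s<t$, the point $\eta(s)$ is within $D'$ of $[p,\eta(t)]$, so the projection of $\eta$ to $[p,q]$ never goes back by more than $D'$. Hence $\eta$ stays within $2D'$ of a monotone parametrization of $[p,q]$. As $p$ and $q$ are within $C_0$ of two points of one orbit, Theorem~\ref{ThA} cuts $[p,q]$ into boundedly many segments, each bounded or close to a leaf.

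This proves the statement for the orbit segments indexed by $[-n,n]$, with constants that depend neither on $x$ nor on $n$. Let $n$ tend to infinity. Along a subsequence, the cutting times converge in $\Z\cup\{\pm\infty\}$. On each nonempty limit interval the leaves and the parameters converge too, because $\Lambda(f)$ is compact. This gives the statement for the whole orbit. The last assertion holds because a monotone sequence is bounded or tends to infinity.
\end{proof}

\section{Examples}\label{SecEx}

\subsection{The hypothesis on fixed points is needed}

The diffeomorphism of \cite[Section 7.2]{GM}, modelled on a torus example of Koropecki and Tal, has trivial rotation set and hence no chaotic piece. It has lifted orbits whose two halves both accumulate on the whole of $\partial\Hy$. So every geodesic is a direction, and $\Lambda(f)$ is not a lamination.

\subsection{An isolated closed geodesic can be crossed}

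Take a Morse--Smale flow $(\psi_t)$ in genus two, transverse to a separating simple closed geodesic $\gamma$, with exactly two closed orbits. We ask that both be non separating, and that some orbit go from one to the other across $\gamma$. Identify $\psi_{[0,3]}(\gamma)$ with $\R/\Z\times[0,3]$, so that $\psi_t(s,u)=(s,u+t)$. Choose a point $z$ of the connecting orbit whose $\psi_1$-orbit misses the arc $\{(t,2-t)\mid0\le t\le1\}$. Let $h$ be a homeomorphism sending $(0,2)$ to $(0,1)$, supported in a thin disc around this arc that misses the orbit of $z$. Set $f=h\circ\psi_1$.

The contractible fixed points of $f$ are rest points of the flow or lie in the disc, so \eqref{I} holds. The fixed point $(0,1)$ turns once around $\gamma$, so $\gamma$ is a periodic geodesic. Orbits cross the separating curve $\gamma$ in one direction only, so no periodic geodesic crosses it. However, a lifted orbit of $z$ goes infinitely far from a lift of $\gamma$ on both sides.

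This shows that several segments are needed in Theorem~\ref{ThA}. It also shows that \cite[Conjecture 1.4]{GT1}, which predicts that one deep crossing of such a geodesic forces a periodic geodesic crossing it, fails without some recurrence assumption.

\end{document}
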